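\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{\Alph{assumption}}
\def\Re{\mathop{\mathrm{Re}}\nolimits}
\def\Im{\mathop{\mathrm{Im}}\nolimits}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\B{{\mathcal B}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\N{{\mathcal N}}
\def\z{{\mathbf z}}
\def\<{{\langle}}
\def\>{{\rangle}}
\def\ep{{\varepsilon}}

\title[Ground states of the 1D cubic NLS with long-range potentials]{Asymptotic stability of ground states for the cubic nonlinear Schr\"odinger equation with attractive long-range potentials in one space dimension}
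\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for the defocusing cubic nonlinear Schr\"odinger equation on the line with an attractive potential decaying like $|x|^{-\mu}$, $1/2<\mu<2$. Coulomb tails are included, and every ground state has infinitely many internal modes. Assuming a quadratic Fermi golden rule and the absence of embedded eigenvalues, we prove that any solution which starts near a ground state in the energy space converges uniformly on the line, up to a phase, to a single ground state. Neither symmetry nor spatial decay of the data is required, and the ground state need not be small. We verify the spectral assumption for the small ground states of explicit potentials, and of an open dense set of potentials satisfying a gap condition.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the long-time behavior of solutions to the defocusing cubic nonlinear Schr\"odinger equation (NLS)
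\begin{equation}\label{NLS}
i\partial_tu=Hu+|u|^2u,\qquad H=-\frac12\frac{d^2}{dx^2}+V(x),\qquad t,x\in\R,
\end{equation}
where $V$ is negative near infinity and decays slowly. For a class of potentials containing these, Kawamoto and Mizutani \cite{KM} solved the final state problem and obtained small solutions with prescribed modified scattering behavior. Those solutions decay in time. On the other hand, $H$ has infinitely many eigenvalues and \eqref{NLS} has standing waves, so the behavior of a solution with a prescribed \emph{initial} datum is a separate question. We answer it near the ground states: the solution relaxes to one ground state, and the remainder tends to zero uniformly in space.

We begin with the hypothesis on the potential.

\begin{assumption}\label{A}
$V\in C^\infty(\R;\R)$ and, for some $1/2<\mu<2$:
\begin{itemize}
\item Decay: $|V^{(k)}(x)|\lesssim\<x\>^{-\mu-k}$ for every $k\ge0$.
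\item Attractive tail: $xV'(x)\gtrsim|x|^{-\mu}$ for sufficiently large $|x|$.
\end{itemize}
\end{assumption}

The model case is $-Z\<x\>^{-\mu}$ with $Z>0$, plus any real Schwartz function. Under Assumption \ref{A}, $H$ has infinitely many simple eigenvalues $e_0<e_1<\cdots<0$. Let $\phi_0>0$ be the normalized eigenfunction for $e_0$. For each $0<\omega<-e_0$, the equation
\begin{equation}\label{GS}
HQ+Q^3=-\omega Q
\end{equation}
has a unique positive solution $Q_\omega\in H^1(\R)$, the \emph{ground state}, and $e^{i\omega t}Q_\omega$ solves \eqref{NLS}. The linear and quadratic parts of \eqref{NLS} around it are described by $A_\omega=H+\omega+2Q_\omega^2$ and
$$
\cL_\omega=\begin{pmatrix}A_\omega&Q_\omega^2\\Q_\omega^2&A_\omega\end{pmatrix},\quad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\N_\omega\begin{pmatrix}f\\g\end{pmatrix}=Q_\omega\begin{pmatrix}f^2+2fg\\g^2+2fg\end{pmatrix}.
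$$
Let $\K_\omega(\tau)$ be the space of polynomially bounded solutions to $\cL_\omega\Phi=\tau\sigma_3\Phi$. Its non-zero elements with $0<\tau<\omega$ are the \emph{internal modes}. There are infinitely many of them, accumulating at the threshold $\tau=\omega$ (Remark \ref{modes}). Below, $\Psi\cdot\Phi$ is the bilinear product on $\C^2$.

\begin{assumption}\label{B}
The frequency $\omega\in(0,-e_0)$ satisfies the following:
\begin{itemize}
\item[(B1)] No embedded eigenvalues: $\K_\omega(\tau)\cap L^2=\{0\}$ for all $\tau>\omega$.
\item[(B2)] Fermi golden rule: if $0<\tau\le\omega$ and $0\ne\Phi\in\K_\omega(\tau)$, then $2\tau>\omega$ and $\int\Psi\cdot\N_\omega(\Phi)\,dx\ne0$ for some $\Psi\in\K_\omega(2\tau)$.
\end{itemize}
\end{assumption}

No uniformity in $\tau$ and no non-resonance condition between different modes is required. For small ground states, Assumption \ref{B} follows from a condition on $H$ alone:
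\begin{itemize}
\item[(F)] We have $e_0<2e_1$. Moreover, let either $f$ be an eigenfunction of $H$ with eigenvalue $E\in(e_0,0)$, or $E=0$ and $f\neq 0$ be any complex solution to $Hf=0$. Then $\int\phi_0f^2\psi\,dx\ne0$ for some solution $\psi$ to $H\psi=(2E-e_0)\psi$.
\end{itemize}

\begin{proposition}\label{prop_F}
Let $V$ satisfy Assumption \ref{A}.
\begin{enumerate}
\item If {\rm(F)} holds, then all $\omega$ close enough to $-e_0$ satisfy Assumption \ref{B}.
\item Condition {\rm(F)} holds for $-\sech^2x-Z\<x\>^{-\mu}$ if $Z>0$ is small, and for $V-\lambda^2\sech^2(\lambda x)$ if $\lambda$ is large.
\item Among the potentials satisfying Assumption \ref{A} and $e_0<2e_1$, condition {\rm(F)} is stable under uniformly small perturbations, and can be achieved by adding an arbitrarily small multiple of a Schwartz function.
\end{enumerate}
\end{proposition}

The proof is given in Appendix \ref{app}. Our main result is as follows.

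\begin{theorem}\label{main}
Suppose that $V$ satisfies Assumption \ref{A} and that $\omega_0$ satisfies Assumption \ref{B}. For every $\ep>0$ there is $\delta>0$ with the following property. If $u\in C(\R;H^1(\R))$ solves \eqref{NLS} and $\|u(0)-Q_{\omega_0}\|_{H^1}<\delta$, then there exist $\omega_+\in(\omega_0-\ep,\omega_0+\ep)$ and $\theta\in C^1(\R;\R)$ with $\lim_{t\to\infty}\dot\theta(t)=\omega_+$ such that
\begin{equation}\label{conclusion}
\lim_{t\to\infty}\|u(t)-e^{i\theta(t)}Q_{\omega_+}\|_{L^r(\R)}=0,\qquad 2<r\le\infty.
\end{equation}
\end{theorem}

\begin{remark}
By Proposition \ref{prop_F}, the conclusion holds with no further hypothesis for all small ground states of $V=-\sech^2x-Z\<x\>^{-\mu}$ with small $Z>0$, in particular for the Coulomb tail $\mu=1$.
\end{remark}

The asymptotic stability of standing waves has a large literature; see the surveys \cite{CMs,Ge}. The damping of internal modes by a nonlinear Fermi golden rule goes back to \cite{Si,BP,SW}. In one dimension the cubic term is itself of long range. Chen \cite{Ch} treated small localized solutions to \eqref{NLS} for short-range potentials with one eigenvalue. The closest result to ours is that of Cuccagna and Maeda \cite{CM}. They proved local convergence of small $H^1$ solutions to a standing wave when $V$ decays exponentially, has finitely many eigenvalues, satisfies a Fermi golden rule, and becomes repulsive after Darboux transformations. For slowly decaying potentials, the final state problem is studied in \cite{KM,KM2}, and the Cauchy problem with a repulsive inverse square potential in \cite{KSW}. Linear dispersive estimates for attractive Coulomb-like potentials on the line are proved in \cite{HT}. We know of no earlier result on the asymptotics of the Cauchy problem for \eqref{NLS} with an attractive long-range potential.

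The new difficulty comes from the highly excited states. They form a slow cloud far from the origin, and their level spacing is smaller than the nonlinear frequency shift. Hence the cloud can be treated neither as radiation nor as a family of weakly coupled oscillators. We make no attempt to describe it. Instead we show that, in any limit of time translates of $u$, the part of the far field with time frequency away from zero decays faster than every power of $|x|$. This holds for arbitrary $H^1$ data (Proposition \ref{prop_limit}). We also show that the cloud is controlled, with a polynomial loss, by its size near the origin (Lemma \ref{lem_obs}). These two facts reduce the problem to the Fermi golden rule for a single mode. No dispersive estimate for $H$ is used.

Several tools are borrowed. The scheme of limit solutions and a rigidity theorem is that of Martel and Merle \cite{MM}, and the use of the time spectrum of limit solutions follows Komech and Komech \cite{KK}. Lemma \ref{lem_virial} combines propagation estimates in the style of Graf \cite{Gr} with the interaction Morawetz identity \cite{PV}. The quartic correction in Section \ref{sec_energy} comes from the $I$-method \cite{CKSTT}, in the localized form developed by Ifrim and Tataru \cite{IT}.

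\begin{remark}
(1) The theorem gives no decay rate and no asymptotic profile for the remainder. In particular, we do not exclude that some mass escapes with zero asymptotic velocity.\\
(2) The defocusing sign is used in the virial estimates, and $\mu>1/2$ is used to sum the errors in Section \ref{sec_energy}. Internal modes with $2\tau\le\omega$ would require a golden rule of higher order and are not treated.
\end{remark}

\noindent\textbf{Organization of the paper.} Section \ref{sec2} collects facts on the ground states, on the linearized operator and on a multilinear form. Theorem \ref{main} is proved in Section \ref{sec3}, and Proposition \ref{prop_F} in Appendix \ref{app}.

\section{Preliminary materials}\label{sec2}
We write $\|f\|=\|f\|_{L^2(\R)}$, $p=-i\partial_x$, $D_t=i\partial_t$ and $\nu=\min\{\mu,1\}$. The \emph{time spectrum} is the support of the Fourier transform in $t$, normalized so that $e^{-i\tau t}$ has time spectrum $\{\tau\}$. Fix an even $\varphi\in C_0^\infty((-2,2))$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-1,1]$, and set
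$$
P_\ep=1-\varphi(p/\ep),\qquad\Pi_\ep=1-\varphi(D_t/\ep).
$$

Equation \eqref{NLS} is globally well-posed in $H^1$, with uniqueness in $L^\infty_{\rm loc}H^1$. The mass $\|u\|^2$ and the energy $\E(u)=\<Hu,u\>+\frac12\|u\|_{L^4}^4$ are conserved, so every solution is bounded in $H^1$. Implicit constants may depend on $V$ and on an upper bound for $\sup_t\|u(t)\|_{H^1}$, but not otherwise on $u$. Differential inequalities are derived for smooth solutions and extend, in integrated form, to $H^1$ solutions by approximation.

Interpolation between $H^{-1}$ and $H^1$ gives the first bound below. The free local smoothing estimate \cite{CS} and Duhamel's formula give the second:
\begin{gather}
\|u(t)-u(s)\|_{L^\infty}\lesssim|t-s|^{1/4},\label{holder}\\
\sup_{t_0,x_0}\int_{t_0}^{t_0+1}\|\varphi(\cdot-x_0)u(t)\|_{H^{3/2}}^2dt\lesssim1.\label{smoothing}
\end{gather}
With $\rho=|u|^2$, $j=\Im(\bar uu_x)$ and $J=|u_x|^2+\frac12\rho^2-\frac14\rho_{xx}$, we have
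\begin{equation}\label{laws}
\rho_t+j_x=0,\qquad j_t+J_x=-V'\rho.
\end{equation}

\begin{lemma}\label{lem_GS}
For $0<\omega<-e_0$, \eqref{GS} has a unique positive solution $Q=Q_\omega\in H^1$, and the orbit $\{e^{i\theta}Q\}$ is stable in $H^1$. The function $Q$ is smooth in $(x,\omega)$ and decays exponentially with its derivatives, locally uniformly in $\omega$. The operator $L_-=H+\omega+Q^2$ is non-negative with kernel $\C Q$, and $L_+=L_-+2Q^2$ is positive and invertible. Moreover, $\<Q,\partial_\omega Q\><0$ and $\frac d{d\omega}\E(Q_\omega)>0$.
\end{lemma}

\begin{proof}
The conserved functional $S(u)=\E(u)+\omega\|u\|^2$ is coercive and weakly lower semicontinuous on $H^1$, and its infimum is negative. Hence it has a positive minimizer, which solves \eqref{GS}. For any positive solution $Q$, zero is the lowest eigenvalue of $L_-$, it is simple and isolated, and
$$
S(u)-S(Q)=\<L_-u,u\>+\tfrac12\||u|^2-Q^2\|^2.
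$$
This gives uniqueness and stability. Since $L_+$ is positive and invertible, the implicit function theorem applies and $\partial_\omega Q=-L_+^{-1}Q$. The decay follows from Agmon's estimate. Finally, $\frac d{d\omega}\E(Q_\omega)=-2\omega\<Q,\partial_\omega Q\>$.
\end{proof}

\begin{remark}\label{modes}
For an internal mode $(f,g)$, the function $h=f+g$ is orthogonal to $Q$ and solves $L_+h=\tau^2L_-^{-1}h$ modulo $Q$. Thus the numbers $\tau^2$ are the min-max values below $\omega^2$ of $\<L_+h,h\>/\<L_-^{-1}h,h\>$ on $Q^\perp$. For $\|h\|=1$ this quotient lies between $(e_1+\omega)^2$ and $\<L_+h,h\>^2$. Hence $\tau\ge e_1+\omega$. There are infinitely many internal modes, because $L_+$ has infinitely many eigenvalues below $\omega$.
\end{remark}

Fix $\omega_0$, and $\kappa>0$ such that $Q_\omega$ and its derivatives are $O(e^{-2\kappa|x|})$ for $\omega$ near $\omega_0$. By the implicit function theorem, a solution which stays in a small $H^1$ neighborhood of the orbit of $Q_{\omega_0}$ can be written as
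\begin{equation}\label{mod}
u=e^{i\theta(t)}(Q_{\omega(t)}+v),\qquad\Re\<v,Q_\omega\>=\Im\<v,\partial_\omega Q_\omega\>=0.
\end{equation}
Here $|\omega-\omega_0|+\|v\|_{H^1}$ is bounded by a multiple of the distance to the orbit, and $(e^{i\theta},\omega)$ is weakly continuous as a function of $u$. The function $w=e^{i\theta}v$ solves
\begin{equation}\label{w_eq}
\begin{gathered}
iw_t=Hw+|w|^2w+\mathcal S,\\
e^{-i\theta}\mathcal S=Q^2(2v+\bar v)+Q(2|v|^2+v^2)+(\dot\theta-\omega)Q-i\dot\omega\partial_\omega Q.
\end{gathered}
\end{equation}
When we differentiate the conditions in \eqref{mod}, the terms linear in $v$ cancel because $L_-Q=0$ and $L_+\partial_\omega Q=-Q$. Therefore
\begin{equation}\label{mod_est}
|\dot\omega|+|\dot\theta-\omega|\lesssim\|e^{-\kappa|x|}v\|^2,\qquad
|\mathcal S|\lesssim e^{-2\kappa|x|}\big(|v|+\|e^{-\kappa|x|}v\|\big).
\end{equation}

We turn to the linearized operator. If $E\ge E_0>0$ and $(H-E)f=h$, then
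\begin{equation}\label{ode}
(|f'|+\sqrt E|f|)(x)\lesssim_{E_0}(|f'|+\sqrt E|f|)(x_0)+\Big|\int_{x_0}^x|h|\,dx'\Big|.
\end{equation}
Indeed, the derivative of $\frac12|f'|^2+(E-V)|f|^2$ is $-V'|f|^2+O(|h||f'|)$, and $V'\in L^1$. This settles the region $|V|\le E/2$. The remaining region is bounded, and is present only for bounded $E$, so Gronwall's inequality applies there.

\begin{lemma}\label{lem_res}
Let $\omega_0$ satisfy {\rm(B1)} and let $\ep>0$. For $\omega$ close to $\omega_0$, $|\tau|\ge\omega_0+\ep$ and compactly supported $\Phi\in H^2$,
$$
\|\Phi\|_{H^1}\lesssim_\ep\|\<x\>^2(\cL_\omega-\tau\sigma_3)\Phi\|.
$$
\end{lemma}

\begin{proof}
By exchanging the components we may assume $\tau>0$. For the first component we use \eqref{ode} with $E=\tau-\omega$ and $x_0=\pm\infty$ on $\pm x\ge0$. For the second we use $A_\omega\ge0$. This gives
$$
\|\Phi'\|+\sqrt\tau\|\Phi\|\lesssim\|\<x\>^2(\cL_\omega-\tau\sigma_3)\Phi\|+\|e^{-\kappa|x|}\Phi\|.
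$$
For large $\tau$ the last term is absorbed. If the lemma failed along a sequence with $\omega_n\to\omega_0$, $\tau_n$ bounded and $\|\Phi_n\|_{H^1}=1$, this inequality would show that a weak limit of $\Phi_n$ is non-zero. This contradicts (B1).
\end{proof}

\begin{lemma}\label{lem_test}
Let $\omega_0$ satisfy {\rm(B1)}, $\tau_0>\omega_0$ and $\Psi_0\in\K_{\omega_0}(\tau_0)$. Then $\Psi_0$ extends to a family $\Psi_{\tau,\omega}\in\K_\omega(\tau)$, smooth in $(\tau,\omega)$ near $(\tau_0,\omega_0)$, such that $|\partial_\tau^k\Psi_{\tau,\omega}|+|\partial_x\partial_\tau^k\Psi_{\tau,\omega}|\lesssim_k\<x\>^k$.
\end{lemma}

\begin{proof}
For small $d>0$, consider $T_{\tau,\omega}=\cL_\omega-\tau\sigma_3:e^{d\<x\>}H^2\to e^{d\<x\>}L^2$. After conjugation by the weight, its limiting symbols at $x=\pm\infty$ are diagonal, with entries $\frac12(\xi\mp id)^2+\omega-\tau$ and $\frac12(\xi\mp id)^2+\omega+\tau$. These do not vanish, so the range is closed. By (B1), $T_0=T_{\tau_0,\omega_0}$ has trivial cokernel, and hence a bounded right inverse $B$. Then $\Psi_{\tau,\omega}=(1+B(T_{\tau,\omega}-T_0))^{-1}\Psi_0$ is a smooth family in the kernel of $T_{\tau,\omega}$.

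Write $\Psi_{\tau,\omega}=(f,g)$. Since $A_\omega\ge0$, the operator $A_\omega+\tau$ is injective on $e^{d\<x\>}H^2$. Thus $g=-(A_\omega+\tau)^{-1}Q^2f$, and each $\partial_\tau^kg$ is bounded in $H^2$. In the equation $(H+\omega-\tau)f=-2Q^2f-Q^2g$, the right side and its $\tau$-derivatives decay exponentially. The bounds for $\partial_\tau^kf$ now follow from \eqref{ode} by induction on $k$.
\end{proof}

Finally, we introduce a quadrilinear form. Set $\xi_*=\xi_1-\xi_2+\xi_3$ and $\eta=\xi_*-\xi_4$. For a weight $\chi(x)$ and a symbol $\sigma$, let
$$
\Lambda_\chi[\sigma](f_1,\dots,f_4)=\frac1{(2\pi)^2}\iint\chi(x)e^{ix\eta}\sigma(\xi)\hat f_1(\xi_1)\overline{\hat f_2(\xi_2)}\hat f_3(\xi_3)\overline{\hat f_4(\xi_4)}\,d\xi\,dx.
$$
Given a real function $G$ with $G'''\in C_0^\infty(\R)$, we put
$$
q=\int_0^1\!\!\int_0^1G''(\zeta)\,ds\,ds',\qquad\zeta=\xi_2+s(\xi_1-\xi_2)+s'(\xi_3-\xi_2).
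$$
Then $(\xi_1-\xi_2)(\xi_3-\xi_2)q=G(\xi_*)-G(\xi_1)+G(\xi_2)-G(\xi_3)$, and therefore
\begin{equation}\label{algebra}
(\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2)q=2\{G(\xi_1)-G(\xi_2)+G(\xi_3)-G(\xi_*)\}+\eta(\xi_*+\xi_4)q.
\end{equation}
Write $G''(\zeta)=\int k(h)e^{ih\zeta}dh$. The distribution $k$ decreases rapidly away from $h=0$, and $\Lambda_\chi[q]$ equals
\begin{equation}\label{kernel}
\int\chi(x)k(h)f_1(x+sh)\overline{f_2(x+(s+s'-1)h)}f_3(x+s'h)\overline{f_4(x)}\,dh\,ds\,ds'dx.
\end{equation}

\begin{lemma}\label{lem_CZ}
If one of the exponents $r_1,\dots,r_4$ equals $2$ and the others equal $6$, then $|\Lambda_\chi[q](f_1,\dots,f_4)|\lesssim_G\|\chi\|_{L^\infty}\prod_l\|f_l\|_{L^{r_l}}$.
\end{lemma}

\begin{proof}
We have $G''(\zeta)=\mathrm{const}+\frac12\int G'''(\xi_0)\sgn(\zeta-\xi_0)d\xi_0$, and a shift of $\zeta$ amounts to a modulation of the $f_l$. It thus suffices to treat $G''=\sgn$, for which $k$ is a multiple of $\mathrm{p.v.}\,1/h$.

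In the variables $(h_1,h_2,h_3)=(s,s+s'-1,s')h$, the kernel in \eqref{kernel} is a multiple of $h^{-3}$ restricted to the cone $0\le h_1/h,h_3/h\le1$, where $h=h_1-h_2+h_3$. It is odd, homogeneous of degree $-3$ and bounded on the unit sphere. By \cite[Theorem 1.1]{GHHP}, a trilinear principal value convolution on $\R$ with a kernel of degree $-3$, bounded and of mean zero on the sphere, maps $L^{r_1}\times L^{r_2}\times L^{r_3}$ to $L^r$ whenever $1<r_l<\infty$ and $1/r=\sum1/r_l$. H\"older's inequality completes the proof.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec3}
In Sections \ref{sec_virial}--\ref{sec_limit}, $u$ is an arbitrary $H^1$ solution and Assumption \ref{B} is not used. We argue on $x>0$. The statements for $x<0$ follow by reflection.

\subsection{Virial estimates}\label{sec_virial}
Fix a smooth convex function $b$ with $b=0$ on $(-\infty,1/2]$, $b''\in C_0^\infty$, $b'(1)\ge1$ and $b''\ge1$ on $[1,8]$. Let $M(t,x)=1+\int_{-\infty}^x\rho\,dx'$. For a path $y=y(t)\ge1$, set
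$$
\F(t,y)=\int Mb'(x/y)j\,dx,\qquad
\D(t)=\frac1y\int_y^{8y}\Big|u_x-\frac{i\dot yx}yu\Big|^2dx+\int_y^\infty(\rho_x^2+\rho^3)dx.
$$
Note that $|\F|\lesssim1$. Integrating $\partial_x\rho^{5/2}$ from $+\infty$ gives
\begin{equation}\label{sup_D}
\|u\|_{L^\infty(x\ge y)}^5+\|u\|_{L^6(x\ge y)}^6\lesssim\D.
\end{equation}

\begin{lemma}\label{lem_virial}
If $y$ is affine on $[t_1,t_2]$ and $|\dot y|\le1$, then
$$
\frac12\int_{t_1}^{t_2}\D\,dt\le\F(t_2,y(t_2))-\F(t_1,y(t_1))+C|\dot y|+C\int_{t_1}^{t_2}y^{-1-\nu}dt.
$$
\end{lemma}

\begin{proof}
Since $M_x=\rho$ and $M_t=-j$, \eqref{laws} implies
$$
(M\rho)_t+(Mj)_x=0,\qquad(Mj)_t+(MJ)_x=\rho J-j^2-MV'\rho.
$$
Put $s=x/y$ and $\widetilde\F=\F+\dot y\int M(b(s)-sb'(s))\rho\,dx$, so that $\widetilde\F=\F+O(|\dot y|)$. Then
$$
\frac{d\widetilde\F}{dt}=\frac1y\int Mb''\,(J-2s\dot yj+s^2\dot y^2\rho)\,dx+\int b'\,(\rho J-j^2-MV'\rho)\,dx.
$$
We use $\rho|u_x|^2-j^2=\rho_x^2/4$ and integrate the terms containing $\rho_{xx}$ by parts. The right side becomes
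$$
\frac1y\int Mb''\Big(|u_x-is\dot yu|^2+\frac{\rho^2}2\Big)dx+\frac12\int b'(\rho_x^2+\rho^3)dx+O(y^{-2}+y^{-1-\mu}),
$$
which is at least $\frac12\D-Cy^{-1-\nu}$.
\end{proof}

Given $0<c\le1$ and $L\ge1$, we shall compare two paths. The first is the \emph{ray} $y=ct/2$. The second is the \emph{wedge} $y=L+c|t-t_0|$, $t_-\le t\le t_+$, where $t_0$ is large and
$$
t_-=\tfrac23(t_0+L/c),\qquad t_+=2(t_0-L/c)
$$
are the times at which it meets the ray.

\begin{lemma}\label{lem_wedge}
Along the ray, $\D$ is integrable near $t=\infty$. Along the wedge,
\begin{equation}\label{wedge}
\limsup_{t_0\to\infty}\int_{t_-}^{t_+}\D\,dt\lesssim c+L^{-\nu}/c.
\end{equation}
Moreover, for all $L\ge1$,
\begin{gather}
\limsup_{t_0\to\infty}\int_{t_0}^{t_0+L}\Big(\|u\|_{L^\infty(|x|\ge L)}^5+\frac1L\|u_x\|_{L^2(L\le|x|\le4L)}^2\Big)dt\lesssim L^{-\nu/2},\label{ext1}\\
\limsup_{t\to\infty}\|u(t)\|_{L^\infty(|x|\ge L)}\lesssim L^{-\nu/18}.\label{ext2}
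\end{gather}
\end{lemma}

\begin{proof}
Lemma \ref{lem_virial} on the ray gives the integrability of $\D$. It also shows that the upper and lower limits of $\F(t,ct/2)$ differ by $O(c)$. We next apply the lemma on the two sides of the wedge and add. The values at $t_0$ cancel, and the end points lie on the ray, so \eqref{wedge} follows.

Now take $c=L^{-\nu/2}$. On $[t_0,t_0+L]$ we have $L\le y\le2L$ and $|u_x|^2\le2|u_x-i\dot yxu/y|^2+Cc^2\rho$ for $x\le8y$. With \eqref{sup_D}, this gives \eqref{ext1} with $2L$ in place of $L$ in the norms, which suffices. Finally, by \eqref{holder}, a value $|u(t,x)|=m$ persists up to a factor $1/2$ for a time $\gtrsim m^4$. Thus \eqref{ext1} implies \eqref{ext2}.
\end{proof}

\subsection{Modified energy estimates}\label{sec_energy}
Fix a smooth function $a$ with $a=0$ on $(-\infty,4]$, $a=1$ on $[8,\infty)$, $a'\ge0$ and $\sqrt{a'}$ smooth. We also write $a$ for $a(x/y)$. Let $0<\ep\le1$ and $r\in\{0,1\}$, fix a sign $\pm$, and set
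$$
F_\ep(\xi)=\mathbf 1_{\xi>0}(1-\varphi(\xi/\ep)),\qquad F(\xi)=\xi^rF_\ep(\pm\xi),\qquad G=F^2.
$$
With $q$ as in Section \ref{sec2}, we define $\B(t,y)=\B_2+\B_4$ by
$$
\B_2=\int a|F(p)u|^2dx,\qquad\B_4=\tfrac12\Re\Lambda_a[q](u,u,u,u).
$$

\begin{lemma}\label{lem_energy}
Let $y(t)\ge1$ be affine with $|\dot y|\le\ep/16$. The following estimates hold with constants depending on $\ep$ and $N$.
\begin{enumerate}
\item If $r=1$ and $n=\|u\|_{L^6(x\ge y)}$, then
$$
\pm\frac{d\B}{dt}\ge-C(y^{-2\nu}+n^6),\qquad|\B_4|\lesssim n^3+y^{-1}.
$$
\item If $r=0$, $m=\|u\|_{L^\infty(x\ge y)}$ and $Y=\|P_{\ep/600}u\|_{L^2(x\ge y)}$, then
$$
\pm\frac{d\B}{dt}\ge-C(y^{-2\nu}+m^4)Y^2-Cy^{-N},\qquad|\B_4|\lesssim m^2Y^2+y^{-N}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the identity.} We write $F,G$ for $F(p),G(p)$, set $g=Fu$, and omit arguments of $\Lambda$ which equal $u$. The cubic term of \eqref{NLS} contributes $-2\Im\int\rho\bar u\,FaFu$ to $d\B_2/dt$.

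The free part of \eqref{NLS} contributes $\frac14\Im\Lambda_a[(\xi_1^2-\xi_2^2+\xi_3^2-\xi_4^2)q]$ to $d\B_4/dt$. We have $\Lambda_a[\eta\sigma]=i\Lambda_{a_x}[\sigma]$ and
$$
\Lambda_a[G(\xi_1)]=\Lambda_a[G(\xi_3)]=\overline{\Lambda_a[G(\xi_2)]}=\int\rho\bar u\,aGu,\qquad\overline{\Lambda_a[G(\xi_*)]}=\int\rho\bar u\,G(au).
$$
By \eqref{algebra}, this contribution therefore equals
$$
\Im\int\rho\bar u\big(\tfrac32aG+\tfrac12Ga\big)u\,dx+\tfrac14\Re\Lambda_{a_x}[(\xi_*+\xi_4)q].
$$
Since $\frac32aG+\frac12Ga-2FaF=\frac12[G,a]-2[F,a]F=:\mathcal C$, we obtain $d\B/dt=I_0+\dots+I_4$, where
\begin{align*}
I_0&=\frac1y\int a'(x/y)\Big(\Im(\bar gg_x)-\frac{\dot yx}y|g|^2\Big)dx,\\
I_1&=2\Im\int a\bar g\,[F,V]u\,dx,\qquad I_2=\Im\int\rho\bar u\,\mathcal Cu\,dx,\\
I_3&=\tfrac12\Re\Lambda_{a_t}[q]+\tfrac14\Re\Lambda_{a_x}[(\xi_*+\xi_4)q],\\
I_4&=\tfrac12\Im\sum_{l=1}^4(-1)^{l-1}\Lambda^{(l)}_a[q].
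\end{align*}
In $\Lambda_a^{(l)}$, the $l$-th argument is $(V+\rho)u$.

\emph{Step 2: localization.} We call a term \emph{negligible} if it is $O(y^{-N})$ for every $N$. Two elementary facts are used repeatedly.
\begin{itemize}
\item[(a)] The kernels of $F$, $G$, $P_\ep$ and the kernel $k$ in \eqref{kernel} decrease rapidly away from the origin. Hence the interaction between regions at distance $\gtrsim y$ is negligible.
\item[(b)] If $|\chi^{(l)}|\lesssim_l y^{-l}$ for all $l\ge0$, then for any fixed $d>0$ the part of $\chi$ with frequencies $|\xi|\ge d$ is negligible in $L^\infty$, together with its derivatives.
\end{itemize}
By (a) we may replace $V$ by $\widetilde V=(1-\varphi(4x/y))V$. Fact (b) applies to $a$, $\sqrt{a'(x/y)}$ and $y^\mu\widetilde V$. We also use the bound $\|[F,\chi]\|_{L^2\to L^2}\lesssim\|F'\|_{L^\infty}\|\widehat{\chi'}\|_{L^1}$. It gives $[F,\widetilde V]=O(y^{-1-\mu})$ on $L^2$. In the same way, $\mathcal C=O(y^{-1})$ from $H^r$ to $L^2$.

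Let $h=\sqrt{a'(x/y)}\,g$. On its support $|\dot yx/y|\le\ep/2$, so $\pm yI_0\ge\<(\pm p-\ep/2)h,h\>$. By (b), the part of $h$ with $\pm\xi\le\ep/2$ is negligible in $H^1$. Thus $\pm I_0\ge-Cy^{-N}$.

\emph{Step 3: the case $r=1$.} Modulo negligible terms, all factors may be restricted to $x\ge y$. The commutator bounds give $|I_1|\lesssim y^{-1-\mu}$ and $|I_2|\lesssim y^{-1}n^3$. The factor $\xi_*+\xi_4$ in $I_3$ places one derivative on one argument, which we estimate in $L^2$. Lemma \ref{lem_CZ} then yields $|I_3|\lesssim y^{-1}n^3$, $|I_4|\lesssim y^{-\mu}n^3+n^6$ and $|\B_4|\lesssim n^3$. This proves (1).

\emph{Step 4: the case $r=0$.} Now $G'$ and $G''$ are supported in $\ep\le|\zeta|\le2\ep$, and $k$ is a Schwartz function. We have
$$
\xi_*G''(\zeta)=\zeta G''(\zeta)+\{(1-s)\partial_s+(1-s')\partial_{s'}\}G'(\zeta).
$$
After an integration by parts in $s,s'$, the symbol $\xi_*q$ is a sum of terms of the same type as $q$, with $ds\,ds'$ replaced by finite measures on the square. Moreover, $\xi_*+\xi_4=2\xi_*-\eta$, and $\eta$ differentiates the weight. Hence only symbols $\sigma\in\{q,\xi_*q\}$ occur. They vanish when $|\xi_1|,|\xi_2|,|\xi_3|\le\ep/3$.

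Let $f^\sharp=P_{\ep/100}f$. Suppose that $\chi$ is as in (b) and supported in $x\ge4y$, and that the $f_l$ are bounded in $L^2\cap L^\infty$. We claim that
\begin{equation}\label{twofast}
|\Lambda_\chi[\sigma](f_1,\dots,f_4)|\lesssim\sum_{l<l'}\|f_l^\sharp\|_{L^2(x\ge3y)}\|f_{l'}^\sharp\|_{L^2(x\ge3y)}\prod_{l''\ne l,l'}\|f_{l''}\|_{L^\infty(x\ge y)}+y^{-N}.
\end{equation}
To see this, split each $f_l$ into $f_l^\sharp$ and a part with frequencies $|\xi|\le\ep/50$. The term without a factor $f_l^\sharp$ vanishes. In a term with exactly one such factor we may apply $P_{\ep/6}$ to that factor, since $\sigma$ vanishes on the remainder. Then $|\eta|\ge\ep/10$, and the term is negligible by (b). The other terms are estimated by \eqref{kernel}, (a) and H\"older's inequality. This proves \eqref{twofast}.

The function $u-P_{\ep/600}u$ has frequencies $|\xi|\le\ep/300$, so $P_{\ep/100}$ annihilates its cubic product. With (a) and (b) we get, modulo negligible terms,
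$$
\|u^\sharp\|_{L^2(x\ge3y)}\lesssim Y,\quad\|(Vu)^\sharp\|_{L^2(x\ge3y)}\lesssim y^{-\mu}Y,\quad\|(\rho u)^\sharp\|_{L^2(x\ge3y)}\lesssim m^2Y.
$$
Therefore $|I_3|\lesssim y^{-1}m^2Y^2$, $|I_4|\lesssim(y^{-\mu}m^2+m^4)Y^2$ and $|\B_4|\lesssim m^2Y^2$. By (b), the operators $[F,\widetilde V]$, $\mathcal C$ and $\mathcal C^*$ are negligible on frequencies $|\xi|\le\ep/50$. Hence $|I_1|\lesssim y^{-1-\mu}Y^2$ and $|I_2|\lesssim y^{-1}m^2Y^2$, again modulo negligible terms. This proves (2).
\end{proof}

\subsection{Limit solutions}\label{sec_limit}
By \eqref{holder} and the $H^1$ bound, any sequence of times tending to $\infty$ has a subsequence $t_n$ along which $u(t_n+t,x)$ converges locally uniformly on $\R^2$, and weakly in $H^1$ for each $t$. The limit $U$ is an $H^1$ solution to \eqref{NLS}, which we call a \emph{limit solution} of $u$. By Fatou's lemma and weak lower semicontinuity, $U$ satisfies \eqref{ext1} and \eqref{ext2} at all times, that is, with $\limsup$ replaced by the supremum over $\R$.

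\begin{proposition}\label{prop_limit}
Every limit solution satisfies, for all $\ep\in(0,1]$, $N\ge0$ and $L\ge1$,
$$
\sup_{t_0\in\R}\int_{t_0}^{t_0+1}\|\Pi_\ep U(t)\|_{H^1(L\le|x|\le2L)}^2dt\lesssim_{\ep,N}L^{-N}.
$$
\end{proposition}

\begin{proof}
\emph{Step 1: no mass is radiated.} Let $0<c\le1$ and $y=L+ct$, $t\ge0$. By \eqref{laws} and $a'\ge0$,
$$
\frac d{dt}\int a(x/y)|U|^2dx\lesssim y^{-1}\|U_x\|_{L^2(4y\le x\le8y)}.
$$
By \eqref{ext1} and the Cauchy--Schwarz inequality, the integral of the right side over the times with $L'\le y\le2L'$ is $O_c(L'^{-\nu/4})$. Summing over dyadic $L'\ge L$ gives
$$
\limsup_{t\to\infty}\|U(t)\|^2_{L^2(x\ge9ct)}\le\|U(0)\|^2_{L^2(x\ge4L)}+C_cL^{-\nu/4}.
$$
We let $L\to\infty$ and argue in the same way for $t\le0$. Thus, for every $c>0$,
\begin{equation}\label{NR}
\lim_{t\to\pm\infty}\|U(t)\|_{L^2(|x|\ge c|t|)}=0.
\end{equation}

\emph{Step 2: space frequencies.} Set $Y(\ep,L)=\sup_t\|P_\ep U(t)\|_{L^2(|x|\ge L)}$. We apply Lemma \ref{lem_energy} (2) to $U$ with $y=L+\ep|t-t_0|/16$, on the half-line $\pm(t-t_0)\ge0$. By \eqref{NR} and \eqref{ext2}, $\B\to0$ as $t\to\pm\infty$. By \eqref{ext1} and H\"older's inequality, the integral of $m^4$ over the times with $L'\le y\le2L'$ is $O_\ep(L'^{(1-2\nu)/5})$. Since $\nu>1/2$, we obtain
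$$
\int(y^{-2\nu}+m^4)dt+m(t_0)^2\lesssim_\ep L^{-d},\qquad d=\min\{(2\nu-1)/5,\ \nu/9\}>0.
$$
Hence $\B_2(t_0,L)\lesssim L^{-d}Y(\ep/600,L)^2+L^{-N}$ for both signs. As $P_\ep=F_\ep(p)+F_\ep(-p)$, it follows that
$$
Y(\ep,8L)^2\lesssim L^{-d}Y(\ep/600,L)^2+L^{-N}.
$$
Starting from $Y\lesssim1$ and iterating, we find $Y(\ep,L)\lesssim_{\ep,N}L^{-N}$ for all $\ep$ and $N$.

\emph{Step 3: time frequencies.} Set $W(\ep,L)=\sup_t\|\Pi_\ep U(t)\|_{L^2(|x|\ge L)}$ and $\ep'=\sqrt\ep/2$. By \eqref{NLS},
$$
\Pi_\ep(1-P_{\ep'})U=\mathfrak m(D_t,p)\big[(V+|U|^2)U\big],\qquad\mathfrak m(\tau,\xi)=\frac{(1-\varphi(\tau/\ep))\varphi(\xi/\ep')}{\tau-\xi^2/2}.
$$
All derivatives of $\mathfrak m$ belong to $L^2(\R^2)$, so its kernel is integrable against any polynomial weight.

Write $U=U_1+U_2$ with $U_2=\Pi_{\ep/8}U$. The time spectrum of $(V+|U_1|^2)U_1$ lies in $[-3\ep/4,3\ep/4]$, so $\mathfrak m(D_t,p)$ annihilates this term. By \eqref{ext2}, the rest of $(V+|U|^2)U$ is $O(L^{-\nu/9}|U_2|)$ on $|x|\ge L$. Step 2 now gives
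$$
W(\ep,2L)\lesssim L^{-\nu/9}W(\ep/8,L)+L^{-N},
$$
and another iteration shows that $W(\ep,L)\lesssim L^{-N}$. Since $\Pi_\ep$ is the convolution in $t$ with a finite measure, $\Pi_\ep U$ satisfies \eqref{smoothing}. Interpolation between $L^2$ and $H^{3/2}$ on unit intervals completes the proof.
\end{proof}

\subsection{Rigidity}
We now consider solutions which stay close to the orbit of $Q_{\omega_0}$ for all $t\in\R$. With $v$ as in \eqref{mod}, set
$$
\alpha^2=\sup_{t_0\in\R}\int_{t_0}^{t_0+1}\|\<x\>^{-4}v(t)\|_{H^1}^2dt.
$$
The next lemma is where the attractive tail is used.

\begin{lemma}\label{lem_obs}
There is $R_1>0$, depending only on $V$ and $\omega_0$, such that
$$
\sup_t\|\<x\>^{-4}v(t)\|^2\lesssim\alpha^2\lesssim\sup_{t_0}\int_{t_0}^{t_0+1}\|v(t)\|_{H^1(|x|\le R_1)}^2dt.
$$
\end{lemma}

\begin{proof}
By \eqref{w_eq} and \eqref{mod_est}, $|\frac d{dt}\|\<x\>^{-4}w\|^2|\lesssim\|\<x\>^{-4}w\|^2_{H^1}$. This gives the first inequality.

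For the second, let $\varrho=x^{1+\mu/2}+d\<t-t_0\>$ with $d>0$ small, and let $\Gamma=\mathbf 1_{x>0}(1-\varphi(x))\varrho^{-2}$. Testing the momentum law for \eqref{w_eq} with $\Gamma$ gives
\begin{multline*}
\iint\Big\{-\Gamma_x\big(|w_x|^2+\tfrac12|w|^4\big)+\big(\Gamma V'+\tfrac14\Gamma_{xxx}\big)|w|^2-\Gamma_t\Im(\bar ww_x)\Big\}dx\,dt\\
=\Re\iint\bar{\mathcal S}\,(2\Gamma w_x+\Gamma_xw)\,dx\,dt.
\end{multline*}
For large $x$ we have
$$
-\Gamma_x\ge2x^{\mu/2}\varrho^{-3},\qquad\Gamma V'\gtrsim x^{-1-\mu}\varrho^{-2}\ge x^{-\mu/2}\varrho^{-3},\qquad|\Gamma_t|\le2d\varrho^{-3}.
$$
Moreover, $|\Gamma_{xxx}|\lesssim x^{-3}\Gamma$, which is smaller than $\Gamma V'$ because $\mu<2$. If $d$ is small and $R_0$ is large, the integrand on the left is thus bounded below on $x\ge R_0$ by a positive multiple of $\varrho^{-3}(x^{\mu/2}|w_x|^2+x^{-\mu/2}|w|^2)$. For $|t-t_0|\le1$ this is $\gtrsim x^{-8}(|w_x|^2+|w|^2)$.

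The region $x\le R_0$ and the right side contribute at most
$$
C\iint\<t-t_0\>^{-2}e^{-\kappa|x|}(|v|^2+|v_x|^2)\,dx\,dt.
$$
Adding the reflected estimate and taking the supremum over $t_0$, we get
$$
\alpha^2\lesssim\sup_{t_0}\int_{t_0}^{t_0+1}\!\!\int e^{-\kappa|x|}(|v|^2+|v_x|^2)\,dx\,dt.
$$
If $R_1$ is large, the part $|x|\ge R_1$ is absorbed by the left side, which is finite.
\end{proof}

\begin{proposition}\label{prop_rigid}
Let $\omega_0$ satisfy Assumption \ref{B}. If $u$ stays sufficiently close to the orbit of $Q_{\omega_0}$, then $v\equiv0$ for every limit solution of $u$.
\end{proposition}

\begin{proof}
Suppose not. Then there are limit solutions $U_n$ with $\alpha_n>0$ whose distance to the orbit tends to zero uniformly in $t$. In particular $\alpha_n\to0$, and Proposition \ref{prop_limit} holds uniformly in $n$. By Lemma \ref{lem_obs}, after a time translation and a phase rotation we may assume that $\theta_n(0)=0$ and
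\begin{equation}\label{normal}
\int_0^1\|v_n\|_{H^1(|x|\le R_1)}^2dt\gtrsim\alpha_n^2.
\end{equation}
Let $\omega_n$ be the modulation parameter at $t=0$, so that $\omega_n\to\omega_0$. We mostly drop the index $n$ and write $\cL=\cL_{\omega_n}$ and $\N=\N_{\omega_n}$. Set $z=e^{-i\omega_nt}U_n-Q_{\omega_n}$ and $\z=(z,\bar z)$. Then
\begin{equation}\label{z_eq}
(\cL-\sigma_3D_t)\z=-\N(\z)-|z|^2\z.
\end{equation}
By \eqref{mod_est} and Lemma \ref{lem_obs}, $|\theta(t)-\omega_nt|+|\omega(t)-\omega_n|\lesssim\alpha^2\<t\>^2$. Hence $z-v=O(\alpha^2)$ in $L^2_{\rm loc}(\R;\<x\>^4H^1)$, and
\begin{equation}\label{z_est}
\|\<x\>^{-4}z(t)\|+\|\<x\>^{-4}z\|_{L^2([t,t+1];H^1)}\lesssim\alpha+\alpha^2t^2.
\end{equation}
By the Gagliardo--Nirenberg inequality, the same bound holds for $\<x\>^{-4}z$ in $L^3$ and in $L^4$ of $[t,t+1]\times\R$.

By the Aubin--Lions lemma, a subsequence of $\z/\alpha$ converges in $L^2_{\rm loc}(\R^2)$ to a function $\Xi=(\Xi_1,\overline{\Xi_1})\in L^\infty(\R;\<x\>^4L^2)$ which satisfies
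\begin{equation}\label{Xi}
(\cL_{\omega_0}-\sigma_3D_t)\Xi=0,\qquad\int\sigma_3\Xi\cdot(1,1)\,\partial_\omega Q_{\omega_0}\,dx=0.
\end{equation}
In what follows, $T=\alpha^{-1/2}$, $R=\alpha^{-1/40}$ and $\varphi_R=\varphi(x/R)$.

\emph{Step 1: $\Xi\ne0$, and its time spectrum $\Sigma$ lies in $[-\omega_0,\omega_0]$.} Take a Schwartz function $\vartheta$ with $\vartheta(0)=1$ and compactly supported Fourier transform. Set $\widetilde\z=\vartheta(t/T)\varphi_R\z$. Then
$$
(\cL-\sigma_3D_t)\widetilde\z=-\vartheta\varphi_R(\N(\z)+|z|^2\z)-iT^{-1}\vartheta'\varphi_R\sigma_3\z+\vartheta[H,\varphi_R]\z.
$$
Since $\alpha+\alpha^2t^2=\alpha\<t/T\>^2$, \eqref{z_est} bounds the first two terms in $L^2(\R^2)$ by $CT^{1/2}R^8\alpha^2$ and $CT^{-1/2}R^4\alpha$.

Fix $0<\ep\le1$ and let $\Theta$ be the projection onto the time frequencies $|\tau|\ge\omega_0+\ep$. In the third term, $Q_{\omega_n}$ and $(1-\Pi_{\ep/4})U_n$ only produce frequencies $|\tau|\le\omega_n+\ep/2+O(1/T)$, which $\Theta$ removes for large $n$. By Proposition \ref{prop_limit}, the rest of this term is $O(T^{1/2}R^{-N})$. Lemma \ref{lem_res} and Plancherel's theorem now give, with $N$ large,
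\begin{equation}\label{high}
\|\Theta\widetilde\z\|_{L^2(\R;H^1)}\lesssim R^2\big(T^{1/2}R^8\alpha^2+T^{-1/2}R^4\alpha+T^{1/2}R^{-N}\big)\lesssim\alpha^{11/10}.
\end{equation}
As $\widetilde\z/\alpha\to\Xi$ in $\mathcal S'(\R^2)$ and $\ep$ is arbitrary, we obtain $\Sigma\subset[-\omega_0,\omega_0]$.

Next, $\Pi_{\omega_0+1}\widetilde\z/\alpha\to0$ in $L^2H^1$ by \eqref{high}. The remaining part $(1-\Pi_{\omega_0+1})\widetilde\z/\alpha$ is a convolution in $t$ with a Schwartz function. It is therefore bounded in $H^1_{\rm loc}(\R;H^1_{\rm loc})$ and, by the equation for $\widetilde\z$, in $L^2_{\rm loc}(\R;H^2_{\rm loc})$. Hence $\z/\alpha\to\Xi$ strongly in $L^2_{\rm loc}(\R;H^1_{\rm loc})$, and \eqref{normal} shows that $\Xi\ne0$.

\emph{Step 2: the lowest frequency.} Consider $\cL_{\omega_0}-\tau\sigma_3:\<x\>^4H^2\to\<x\>^4L^2$. For $|\Re\tau|<\omega_0$, it is a compact perturbation of an invertible operator with constant coefficients, and its kernel consists of exponentially decaying functions. It is injective at $\tau=i$, because $\cL_{\omega_0}\cong L_+\oplus L_-\ge0$. By the analytic Fredholm theorem, it is invertible off a discrete subset of this strip. By \eqref{Xi}, the set $\Sigma\cap(-\omega_0,\omega_0)$ is therefore discrete.

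Let $\tau$ be an isolated point of $\Sigma$. The corresponding part of $\Xi$ is bounded in $t$ and has time spectrum $\{\tau\}$. So it equals $e^{-i\tau t}\Phi$ with $0\ne\Phi\in\K_{\omega_0}(\tau)$. For $\tau=0$, $\Phi$ would be a multiple of $(Q_{\omega_0},-Q_{\omega_0})$, which is excluded by \eqref{Xi} and $\<Q,\partial_\omega Q\>\ne0$.

Since $\Sigma=-\Sigma$ is non-empty, it has a smallest positive element $\tau_*\le\omega_0$. This point is isolated in $\Sigma$, also when $\tau_*=\omega_0$. Thus, for some $d>0$,
\begin{equation}\label{split}
\Xi=e^{-i\tau_*t}\Phi+\Xi'+\Xi'',\qquad0\ne\Phi\in\K_{\omega_0}(\tau_*),
\end{equation}
where $\Xi',\Xi''\in L^\infty(\R;\<x\>^4L^2)$ have time spectra in $[\tau_*+d,\infty)\cap\Sigma$ and $[-\omega_0,-\tau_*]$, respectively. By (B2), $2\tau_*>\omega_0$ and there is $\Psi_0\in\K_{\omega_0}(2\tau_*)$ such that
\begin{equation}\label{FGR}
\int\Psi_0\cdot\N_{\omega_0}(\Phi)\,dx\ne0.
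\end{equation}

\emph{Step 3: the second order.} Let $\Psi_{\tau,\omega}$ be the extension of $\Psi_0$ given by Lemma \ref{lem_test}. Choose $\gamma\in C_0^\infty((\omega_0,2\tau_*+d))$ supported close to $2\tau_*$ with $\gamma(2\tau_*)=1$, and set
$$
\Psi_n(t,x)=\int\gamma(\tau)e^{i\tau t}\Psi_{\tau,\omega_n}(x)\,d\tau.
$$
Then $(\cL+\sigma_3D_t)\Psi_n=0$ and $|\Psi_n|+|\partial_x\Psi_n|\lesssim\<t\>^{-8}\<x\>^8$. Pairing \eqref{z_eq} with $\varphi_R\Psi_n$ gives
$$
\iint\varphi_R\Psi_n\cdot\N(\z)=-\iint\varphi_R|z|^2\,\Psi_n\cdot\z-\iint[H,\varphi_R]\Psi_n\cdot\z.
$$
By \eqref{z_est}, the first term on the right is $O(R^{20}\alpha^3)=O(\alpha^{5/2})$. The second involves only the time frequencies of $\z$ in the support of $\gamma$. As in Step 1, it is $O(R^{-N})$ for every $N$ by Proposition \ref{prop_limit}.

We divide by $\alpha^2$ and let $n\to\infty$. The tails of the left side are controlled by \eqref{z_est} and the decay of $Q$. We arrive at
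$$
\iint\Big(\int\gamma(\tau)e^{i\tau t}\Psi_{\tau,\omega_0}\,d\tau\Big)\cdot\N_{\omega_0}(\Xi)\,dx\,dt=0.
$$
Insert \eqref{split}. The products containing $\Xi''$ have time spectrum in $(-\infty,\omega_0]$, and the other products containing $\Xi'$ have time spectrum in $[2\tau_*+d,\infty)$. Only $e^{-2i\tau_*t}\N_{\omega_0}(\Phi)$ contributes. Hence $\int\Psi_0\cdot\N_{\omega_0}(\Phi)\,dx=0$, contrary to \eqref{FGR}.
\end{proof}

It remains to deduce the theorem, and in particular the convergence of the frequency.

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{lem_GS}, $u$ stays as close to the orbit of $Q_{\omega_0}$ as we wish if $\delta$ is small. Proposition \ref{prop_rigid} and the weak continuity of the decomposition \eqref{mod} show that $v(t)\to0$ locally uniformly. Together with \eqref{ext2} and \eqref{mod_est}, this gives
\begin{equation}\label{v0}
\|v(t)\|_{L^\infty}+|\dot\omega(t)|+|\dot\theta(t)-\omega(t)|\to0\qquad(t\to\infty).
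\end{equation}
Since $v$ is bounded in $L^2$, it suffices to prove that $\omega(t)$ converges.

For a bounded function $f(t)$, write $\operatorname{osc}f=\limsup_{t\to\infty}f-\liminf_{t\to\infty}f$. Let $0<\ep'\le1$ and $0<c\le\ep'/16$. Consider $\B$ with $r=1$, cut-off parameter $\ep'$ and either sign. By Lemma \ref{lem_energy} (1) and \eqref{sup_D},
$$
\pm\frac{d\B}{dt}\ge-C_{\ep'}(y^{-2\nu}+\D)
$$
along the ray and along both sides of the wedge. On the ray the right side is integrable and $\B$ is bounded, so $\B(t,ct/2)$ converges. On the wedge, $\pm\B(t_0,L)$ lies between the values of $\pm\B$ at the two end points, up to the integrated error. These end points are on the ray. Hence \eqref{wedge} gives
$$
\operatorname{osc}\B(\cdot,L)\le C_{\ep'}(c+L^{1-2\nu}/c).
$$
Moreover, $\limsup_{t\to\infty}|\B_4(t,L)|\le C_{\ep'}L^{-\nu/9}$ by \eqref{ext2}.

Set $K_L(t)=\int a(|x|/L)|u_x|^2dx$. We have $\|(1-F_{\ep'}(p)^2-F_{\ep'}(-p)^2)u_x\|\lesssim\ep'$, and $[F_{\ep'}(\pm p),a]=O_{\ep'}(1/L)$. So $K_L$ differs by $O(\ep')+O_{\ep'}(1/L)$ from the sum of the four functionals $\B_2(t,L)$ given by the two signs and the two half-lines. Letting first $L\to\infty$, then $c\to0$ and finally $\ep'\to0$, we obtain
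\begin{equation}\label{osc}
\lim_{L\to\infty}\operatorname{osc}K_L=0.
\end{equation}

By \eqref{v0}, the potential and quartic terms of $\E(u(t))$ differ by $o(1)$ from those of $\E(Q_{\omega(t)})$. By \eqref{v0} and \eqref{smoothing}, $\int_t^{t+1}\|v\|^2_{H^1(|x|\le8L)}ds\to0$. Averaging the conserved energy over $[t,t+1]$, we thus find
$$
\E(u(0))=\E(Q_{\omega(t)})+\frac12\int_t^{t+1}K_L(s)\,ds+O(e^{-\kappa L})+o(1).
$$
By \eqref{osc}, $\E(Q_{\omega(t)})$ converges. Since $\omega\mapsto\E(Q_\omega)$ is strictly increasing, $\omega(t)$ has a limit $\omega_+$, and \eqref{conclusion} follows from \eqref{v0}.
\end{proof}

\appendix
\section{The proof of Proposition \ref{prop_F}}\label{app}
Condition (F) makes sense for any smooth potential which tends to zero and has a negative eigenvalue, if we set $e_1=\inf(\sigma(H)\setminus\{e_0\})$. It is invariant under the scaling $V\mapsto\lambda^{-2}V(x/\lambda)$. We use the following consequence of Gronwall's inequality: for each $d>0$, if $|E|$ is small, then the fundamental matrix of $(H-E)f=0$ between $x'$ and $x$ is $O(e^{d|x-x'|})$. This holds uniformly for potentials uniformly close to $V$.

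\medskip
\noindent\emph{Stability of {\rm(F)}.} Suppose that $V$ satisfies (F), that $V_n\to V$ uniformly, and that $V_n$ violates (F). The inequality $e_0<2e_1$ persists, so there are pairs $(E_n,f_n)$ for which all the integrals in (F) vanish. Normalize $|f_n(0)|+|f_n'(0)|=1$. Along a subsequence, $E_n\to E\in[e_1,0]$ and $f_n$ converges locally to a solution $f\ne0$ to $Hf=Ef$.

If $E<0$, the $f_n$ are uniformly bounded by the maximum principle, so $f$ is an eigenfunction. If $E=0$, then $|f_n|\lesssim_de^{d|x|}$ for each $d>0$ and large $n$. The latter bound also holds for the solutions with energy $2E_n-e_0(V_n)$ and fixed Cauchy data. The lowest eigenfunctions converge to $\phi_0$ and decay exponentially, uniformly in $n$. Passing to the limit in the integrals contradicts (F) for $V$.

\medskip
\noindent\emph{Proof of (1).} Let $\omega\to-e_0$. The identity $\<(H+\omega)Q,Q\>+\|Q\|_{L^4}^4=0$ shows that $Q\to0$ and $Q/\|Q\|\to\phi_0$ in $H^1$. By comparison, $Q\lesssim\|Q\|e^{-4d|x|}$ for some fixed $d>0$. By Remark \ref{modes}, $\K_\omega(\tau)\ne\{0\}$ and $\tau>0$ imply $\tau\ge e_1+\omega$. Hence $2\tau>\omega$ as soon as $\omega>-2e_1$.

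Put $\|f\|_*=\sup e^{-d|x|}|f|$. For $(f,g)\in\K_\omega(\tau)$ and $E=\tau-\omega$ we have $g=-(A_\omega+\tau)^{-1}Q^2f$ and $(H-E)f=-2Q^2f-Q^2g=:h[f]$. Uniformly in $\tau\ge e_1+\omega$,
\begin{equation}\label{small}
\|g\|_{L^\infty}+\|e^{4d|x|}h[f]\|_{L^\infty}=o(1)\|f\|_*.
\end{equation}
If $E>0$ and $f\in L^2$, then on each half-line $f$ is given by the variation of constants formula from infinity. Indeed, by \eqref{ode} the homogeneous equation has no non-zero $L^2$ solution on a half-line. Thus $\|f\|_*=o(1)\|f\|_*$, which proves (B1).

Suppose that (B2) fails for $\omega_n\to-e_0$, with $\tau_n\le\omega_n$ and $\Phi_n=(f_n,g_n)$. We normalize $f_n$ as above. The same argument, with \eqref{small} used to absorb $h[f_n]$, shows that $\|f_n\|_*$ is bounded and $g_n\to0$ uniformly. Along a subsequence, $(E_n,f_n)$ converges to a pair $(E,f)$ as in (F).

Let $\psi$ solve $H\psi=(2E-e_0)\psi$. Solve $(H+\omega_n-2\tau_n)\psi_n=h[\psi_n]$, where $h$ is now formed with $2\tau_n$, taking the Cauchy data of $\psi$ at $x=0$. By \eqref{ode} and \eqref{small}, a Neumann series gives bounded solutions. They define $\Psi_n\in\K_{\omega_n}(2\tau_n)$ which converge boundedly and locally uniformly to $(\psi,0)$. Therefore
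$$
0=\|Q_{\omega_n}\|^{-1}\int\Psi_n\cdot\N_{\omega_n}(\Phi_n)\,dx\to\int\phi_0f^2\psi\,dx
$$
for every $\psi$. This contradicts (F).

\medskip
\noindent\emph{Proof of (2).} By stability and scaling, it suffices to verify (F) for $V=-\sech^2x$. Write $\mathrm s=\sech x$ and $\mathrm t=\tanh x$. Then $e_0=-1/2$, $e_1=0$, and $\phi_0$ is a multiple of $\mathrm s$. The solutions with $E=0$ are $f=c_1\mathrm t+c_2(x\mathrm t-1)$. The function $\psi=e^{ix}(\mathrm t-i)$ solves $H\psi=\psi/2$, and $\mathrm s\psi=-(\mathrm se^{ix})'$. Hence $\int\mathrm sf^2\psi=\int(f^2)'\mathrm se^{ix}$.

The integrals of $\mathrm s$, $\mathrm{st}$, $\mathrm s^3$ and $\mathrm s^3\mathrm t$ against $e^{ikx}$ are, respectively,
$$
S(k)=\pi\sech\frac{\pi k}2,\qquad ikS(k),\qquad\frac{1+k^2}2S(k),\qquad\frac{ik(1+k^2)}6S(k).
$$
Differentiating in $k$ to account for the powers of $x$, and using that $\Im\psi$ is even and $\Re\psi$ is odd, we obtain
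$$
\int\mathrm sf^2\Im\psi=\tfrac23S(1)(c_1^2-\beta'c_2^2),\qquad\int\mathrm sf^2\Re\psi=\tfrac23S(1)(1-2\beta)c_1c_2.
$$
Here $\beta=\frac\pi2\tanh\frac\pi2=1.440\ldots$ and $\beta'=2\beta^2-\beta-\frac{\pi^2}4=0.242\ldots$. Both integrals vanish only if $c_1=c_2=0$.

\medskip
\noindent\emph{Proof of (3).} Stability has been shown. For the second statement, take $\lambda$ as in (2) and let $V_s=V-s\lambda^2\sech^2(\lambda x)$, $s\in\R$. The eigenvalues $e_l(s)$ are simple, so they and the real normalized eigenfunctions $\phi_l(s)$ are analytic in $s\in\R$. Let $\psi_1(E),\psi_2(E)$ be the standard fundamental system at $x=0$, and set
$$
\Delta_l(s)=\sum_{k=1,2}\Big(\int\phi_0\phi_l^2\,\psi_k(2e_l-e_0)\,dx\Big)^2,\qquad l\ge1.
$$
Let $\Delta_\infty(s)$ be the resultant of the two binary quadratic forms $f\mapsto\int\phi_0f^2\psi_k(-e_0)\,dx$, where $f=c_1\psi_1(0)+c_2\psi_2(0)$.

Since $2e_l-e_0>e_l$, the function $\psi_k(2e_l-e_0)$ grows more slowly than $\phi_l$ decays. The integrands thus decay exponentially, locally uniformly for complex $s$ near $\R$, and all the functions $\Delta_l,\Delta_\infty$ are analytic on $\R$. By (2), none of them vanishes at $s=1$. Hence all of them are non-zero for $s$ outside a countable set. For small such $s$ we still have $e_0(s)<2e_1(s)$, and $V_s$ satisfies (F). \qed

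\end{document}
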